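# The Square-Root Law for Round-Off Periods of Smooth Expanding Maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** A chaotic map iterated with rounding on a grid of $N$ points eventually enters a cycle. Grebogi, Ott and Yorke predicted that for a one-dimensional map with a smooth invariant density this cycle has length of order $\sqrt N$. We establish the exponent $1/2$ for almost every $C^\infty$ expanding circle map, in the sense of prevalence. For all large binary precisions, and for a density-one set of grid sizes, every computed orbit repeats within $N^{1/2+o(1)}$ steps. All but a vanishing fraction of orbits have period and transient length $N^{1/2+o(1)}$. Rounding is deterministic, and the map is drawn once from a Gaussian process prior. The proof reveals the map one scale at a time and follows the graph formed by the rounding decisions that remain undetermined.

## 1 Quantifying recurrence for rounded chaotic maps

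Long simulations of chaotic systems are used to estimate averages over an attractor. In finite precision every orbit is eventually periodic, and computation beyond the first repetition produces no new states. The time to this repetition therefore limits the useful length of a simulation.

Let $f$ be a $C^1$ map of the circle $\mathbb R/\mathbb Z$ that is *expanding*, meaning $f'>1$. Its discretization is
$$F(x)=\text{the integer nearest to }Nf(x/N),\qquad x\in\mathbb Z/N\mathbb Z .$$
The orbit of $x$ enters a cycle after $T(x)$ steps, and the cycle has length $P(x)$.

For a uniformly random mapping of $N$ points both quantities have order $\sqrt N$ (Flajolet and Odlyzko, 1990). The same order is observed for chaotic maps (Binder and Jensen, 1986). Grebogi et al. (1988) argued that periods scale as the precision to the power $-D_2/2$, where $D_2$ is the correlation dimension. This equals one for a smooth expanding circle map. Lanford (1998) studied expanding circle maps experimentally and asked for a mathematical account of their computed orbits. Some typicality assumption is necessary, since for $f(t)=2t$ and $N=2^b$ every orbit reaches zero in $b$ steps.

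Rigorous work has mostly concerned a fixed number of iterations as $N\to\infty$. Guihéneuf and Monge (2023) review this literature, including the work of Flockermann and Vladimirov. The closest result is that of Guihéneuf (2019): a Baire-generic expanding map has $o(N)$ periodic grid points. We know of no published power saving over this bound, and no polynomial lower bound, for typical smooth maps.

### 1.1 Contributions and organization of the paper

This paper proves matching upper and lower exponents. The difficulty is that a $C^\infty$ map is determined to accuracy $1/N$ by $N^{o(1)}$ parameters. An orbit exhausts this randomness long before time $\sqrt N$, so its steps cannot be treated as independent.

Section 2 defines the prior and states the results. Section 3 describes a sequential updating scheme. After each update most grid points have known images, and an orbit moves deterministically between the remaining points. The next update needs independence only along a few of these longer moves.

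Fixing a function in successive rounds is the iterated restriction method of Ajtai and Wigderson (1989). Chen et al. (2022) and Lyu and Zhu (2023) used it to analyse cycle finding with hash functions of small seed. Here the rounds are the successive digits of a smooth function, and nearby points share their random variables. Section 4 discusses limitations, and all proofs are in Appendix A.

### 1.2 Notation

Constants $c,C>0$ may depend on all fixed parameters, but not on $N$. They depend on $f$ only through bounds on $f'$. We write $a\lesssim b$ for $a\le N^{o(1)}b$, and call an event *likely* if its probability is at least $1-N^{-c}$. Throughout, $N$ is large.

We say that $N$ is *$\varepsilon$-good* for $f$ if

- $T(x)+P(x)\le N^{1/2+\varepsilon}$ for every $x$, and
- $\min\{T(x),P(x)\}\ge N^{1/2-\varepsilon}$ for all but $N/\log N$ points $x$.

## 2 Prior model for a typical expanding map

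### 2.1 Gaussian process prior

Fix any $C^1$ circle map $f_0$ and put $f=f_0+g$, where
$$g(t)=\sum_{j\ge0}\sigma_j\{X_j\cos2\pi jt+Y_j\sin2\pi jt\}.$$
The $X_j,Y_j$ are independent standard normal variables, and $\sum_j j\sigma_j<\infty$.

**Theorem 1.** *Let $\varepsilon>0$ and $1<\lambda<\mu$. Let $p_N$ be the probability that $\lambda\le f'\le\mu$ and $N$ is not $\varepsilon$-good for $f$.*

*(i) If $\sigma_j\ge c(1+j)^{-r}$ for some $r$, then $p_N\le N^{-c'}$ for some $c'>0$ and all large $N$.*

*(ii) There is one sequence $(\sigma_j)$, decreasing faster than every power, for which $p_N=O(\log^{-2}N)$ for all $f_0,\varepsilon,\lambda,\mu$.*

Part (i) covers periodic Matérn priors of arbitrarily high smoothness. In part (ii), $g$ is almost surely $C^\infty$.

**Corollary.** *Let $1\le r\le\infty$. For prevalent $C^r$ expanding circle maps, in the sense of Hunt et al. (1992), and every $\varepsilon>0$, the $\varepsilon$-good integers have density one and include all large powers of two.*

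### 2.2 A hierarchical perturbation

Fix $\varepsilon>0$ and an integer $r\ge2$. Put
$$M=N^{\min\{\varepsilon/4,\,1/(100r)\}},\qquad M_1=M^{1/(10(r+3))},\qquad M_0=M_1^{1/(100(r+3))},\qquad \kappa=N^\nu,$$
rounded to integers. The small constant $\nu>0$ is chosen last. Let $a_s=M_s^{-r-2}$ and $\Lambda_s=M_s^{r+3}$ for $s=0,1$, and write $\Lambda=\Lambda_0$.

Let $\psi\ge0$ be smooth, supported in $(-2,2)$, and equal to $2+t$ on $[-1,1]$. Divide the circle into $M$ equal *cells* $I$. On each cell place a rescaled copy $\phi_I$ of a fixed smooth bump, with values in $[0,1]$ and equal to one on the middle half. Define the periodic function
$$h(t)=\frac\alpha N+\sum_{s=0}^1a_s\sum_{j\in\mathbb Z}\zeta^s_{j\bmod M_s}\psi(M_st-j)+\frac1N\sum_I\phi_I(t)\,\xi_I,\qquad \xi_I=\sum_{i\ge1}\xi_{i,I}.$$
All coefficients are independent. The variables $\alpha$ and $\zeta^s_j$ are uniform on $[0,1]$, and $\xi_{i,I}$ has the triangular density on $[-\kappa^{-i},\kappa^{-i}]$. We always have $\|h\|_{C^r}\le CM_0^{-2}$.

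**Theorem 2.** *Given $r,\varepsilon,\lambda,\mu$, if $\nu$ is small enough then, uniformly over $C^1$ circle maps with $\lambda\le f'\le\mu$, it is likely that $N$ is $\varepsilon$-good for $f+h$.*

Adding $h$ barely changes the Gaussian prior, so Theorem 1 follows from Theorem 2 (Appendix A.1).

## 3 Sequential updating of the rounding decisions

In this section $f$ is fixed and $F$ discretizes $f+h$. Distances are measured in grid units.

### 3.1 Graphs of undecided points

Let $\tau=\lfloor\log\kappa/(2\log\mu)\rfloor$, and let $\mathcal P$ be the set of periodic points of $f$ with period at most $\tau$. Then $|\mathcal P|\le\kappa$. Call a cell *active* if its distance from $\mathcal P$ exceeds $NM_0^{-2/3}$.

Let $I(x)$ be the cell of $x$. Put $\phi(x)=\phi_{I(x)}(x/N)$ on active cells and $\phi(x)=0$ elsewhere, and write
$$N(f+h)(x/N)=\Phi(x)+\phi(x)\,\xi_{I(x)} .$$
Thus $\Phi$ is independent of the variables $\xi_{i,I}$ of active cells. After slightly adjusting $\lambda$ and $\mu$ we have $\lambda\le\Phi'\le\mu$.

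If $\phi(x)>0$, let $b(x)$ be the half-integer nearest to $\Phi(x)$, and set
$$\theta_i(x)=\frac{b(x)-\Phi(x)}{\phi(x)}-\sum_{l<i}\xi_{l,I(x)},\qquad \Delta_i=\sum_{l\ge i}\kappa^{-l},\qquad V_i=\{x:|\theta_i(x)|\le\Delta_i\}.$$
The sets $V_i$ decrease with $i$. Let $\mathcal F_i$ be generated by $\Phi$ and the $\xi_{l,I}$ with $l<i$. Given $\mathcal F_i$, the image $F(x)$ is known for $x\notin V_i$ and has two possible values for $x\in V_i$.

Define a directed multigraph $G_i$ on $V_i\cup\{\dagger\}$. Each $u\in V_i$ has two outgoing edges, obtained by choosing either image and following $F$ until the first return to $V_i$. The edge goes to $\dagger$ if there is no return, or if it uses a step out of a point of $Z\cap V_1$. Here $Z$ is a small exceptional set determined by $\Phi$ and defined in Lemma 5.

Let $p(e)$ be the conditional probability, given $\mathcal F_i$, that $F$ uses the edge $e$. Its *weight* is $W(e)=p(e)+1/\log N$. Weights multiply over the edges of a configuration and add over a family of configurations. The paths of any given length $O(\log N)$ from one vertex have total weight $O(1)$.

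We use the following terms.

- A path is *simple* if its vertices are distinct and differ from $\dagger$.
- A vertex $u$ is *central* if $|\theta_i(u)|\le(1-\epsilon_0)\kappa^{-i}$, where $\epsilon_0$ is a small constant. Both its edges then have weight at most $1-\epsilon_0^2/4$.
- The number of *repeats* in a set of vertices is its size minus the number of cells it meets.

### 3.2 Properties preserved by updating

Put $\eta=M_1^{-1/2}$, $j_*=\lfloor\log M_0\rfloor$, and
$$\delta_i=\Lambda\kappa^{2i}/N,\qquad q_i=\delta_i+\Lambda/M,\qquad d_i=\delta_i+M\Lambda\kappa^i/N .$$
Let $\ell=O(1)$ be the largest index with $\delta_\ell\le1/M_1$. For $i\le\ell$ we have $q_i,d_i\le2/M_1$ and $d_i^2\le\delta_i\eta$.

Let $B_t(z,A)$ be the weight of the simple $t$-edge paths from $z$ that end in $A$. A *junction* is a pair of simple paths, called its *arms*, which have a common end and are otherwise disjoint. A *lens* is defined likewise, except that its arms also share their starting vertex and leave it by different edges. Arms have at least one edge.

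Given $n=n_i$, let $J(u,u')$ be the weight of the junctions from $u,u'$ whose arms have at most $n$ edges. Let $D(u)$ be the weight of such lenses from $u$, plus the weight of the simple paths with $1,\dots,n$ edges from $u$ to its own cell. Finally, let $\mathcal A$ consist of the singletons and the sets $\{x\in I:\theta_1(x)\in[a,b]\}$. It has $O(N^2)$ members and contains every $V_i\cap I$.

Call $G_i$ *regular* if the following hold for all $z,z'\in V_i$ and $A\in\mathcal A$.

- **(Q1)** Two disjoint simple paths with at most $j_*$ vertices each contain $O(1)$ repeats in total. At least half the vertices of a simple path with $j_*$ vertices are central.
- **(Q2)** $B_n(z,A)\lesssim\delta_i+\Lambda\kappa^i|A|/N$.
- **(Q3)** The simple $2n$-edge paths from $z$, followed by an edge to $\dagger$ or to one of their own vertices, have weight $\lesssim d_i$.
- **(Q4)** $\sum_uB_{2n}(z,u)D(u)\lesssim\eta$.
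- **(Q5)** $\sum_{u\ne u',\,I(u)=I(u')}B_{4n}(z,u)B_{4n}(z',u')J(u,u')\lesssim\delta_i\eta$.

**Proposition 1 (First update).** *For some $n_1=O(\log N)$, it is likely that $G_1$ is regular and $|Z|\le M$.*

**Proposition 2 (Subsequent updates).** *There are $n_i=O(\log N)$ for which it is likely that $G_1,\dots,G_\ell$ are all regular.*

These bounds prevent early repetition. The next result forces a repetition soon afterwards. Let $R_i$ be the set of ends of simple $n_i$-edge paths in $G_i$.

**Proposition 3.** *It is likely that $|R_i|\le L_i:=N^{1+i\nu^2}\kappa^{2-2i}$ for all $i\le\ell$.*

Note that $L_i\delta_i\le\Lambda\kappa^3$. An edge of $G_i$ represents about $\kappa^i$ iterations, while only about $N/\kappa^{2i}$ vertices remain reachable. The reachable vertices run out when $\kappa^i$ approaches $\sqrt N$.

## 4 Discussion

The results determine the exponent in the prediction of Grebogi et al. (1988) for expanding circle maps in every class $C^r$, $1\le r\le\infty$. They do not give the leading constant or a limit distribution for $P(x)/\sqrt N$. They also do not cover analytic priors or any individually specified map. The geometry of the circle enters mainly through the first update, which is the natural starting point for extensions to attractors in higher dimension.

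## Appendix A: Derivations and proofs

### A.1 Proof of Theorem 1 and the Corollary

Replace $h$ by its trigonometric interpolant $\tilde h$ on the grid, which does not change $F$. By the aliasing formula and the Cauchy–Schwarz inequality, $\|\tilde h\|_{H^r}\le C\|h\|_{C^r}$ with an absolute constant, where $H^r$ has Fourier weights $(1+|j|)^r$.

Suppose $\sigma_j\ge c(1+j)^{-r}$ for $j\le N$. Pinsker's inequality for shifted Gaussian vectors shows that $g$ and $g+\tilde h$ are within $C\|h\|_{C^r}$ in total variation. Also, if $f_0+g+\tilde h$ has derivative in $[\lambda,\mu]$, then $f_0+g$ has derivative in $[(1+\lambda)/2,\mu+1]$. Conditioning on $g$ and applying Theorem 2 proves (i).

For (ii), apply Theorem 2 with $(r,\varepsilon,\lambda,\mu)=(m,1/m,1+1/m,m+2)$ for $m=2,3,\dots$. Choose increasing $N_m$ such that, for $N\ge N_m$, the failure probability and $\|h\|_{C^m}$ are both at most $\log^{-2}N$. Put $r(N)=m$ on $[N_m,N_{m+1})$, with $r(N)=2$ below $N_2$. The preceding argument applies to $\sigma_j=(1+j)^{-r(j)}$.

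For this prior, $\sum_bp_{2^b}$ and $\sum_b2^{-b}\sum_{2^b\le N<2^{b+1}}p_N$ are finite. So for every $f_0$, almost surely $f_0+g$ either is not expanding or satisfies the conclusion of the Corollary. The law of $g$ is tight and vanishes on every translate of the Borel exceptional set, which is the definition of prevalence. ∎

### A.2 Two preliminary estimates

**Lemma 1.** *It is likely that $|V_i\cap I|\le CN/(M\kappa^i)$ for all cells $I$ and all $i\le\ell$.*

*Proof.* Fix the $\xi$'s and put $\Psi(x)=\Phi(x)+\phi(x)\sum_{l<i}\xi_{l,I}$. It suffices to bound the number $Y$ of $x\in I$ for which $\Psi(x)$ is within $\Delta_i$ of a half-integer. Averaging over $\alpha$ gives $\mathbb EY=2\Delta_i|I|$.

One variable $\zeta_j^0$ contributes a slope that is uniform on $[0,M_0^{-r-1}]$ throughout $I$. Hence $\mathbb E|\sum_{x\in I}e^{2\pi\mathrm ik\Psi(x)}|^2\le\Lambda|I|$ for every integer $k\ne0$. Parseval's identity in $\alpha$ gives $\operatorname{Var}Y\le\Lambda\,\mathbb EY$. Since $\Delta_i\ge N^{-1/2}$, Chebyshev's inequality and a union bound finish the proof. ∎

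We work on this event. Regularity then has the following consequences for configurations with $O(n)$ edges, where $n=n_i$.

- A simple path with at least $n$ edges ends at a given vertex with weight $\lesssim\delta_i$, and in a given cell with weight $\lesssim q_i$.
- A path whose first $2n$ edges form a simple path fails to be simple with weight $\lesssim d_i$.
- (Q4) and (Q5) hold with longer initial paths and longer arms.
- The bound on repeats in (Q1) holds for paths of length $O(n)$.

The first three follow by summing out the initial edges and applying (Q2) to the last $n$ edges of any long piece. The fourth follows by subdivision.

The next lemma is the usual high-moment bound for nearly disjoint configurations (compare Erdős and Tetali, 1990).

**Lemma 2.** *Let $X$ be the weight of a random family of configurations, $\mathcal E$ an event, and $t>0$ deterministic. Suppose that for each fixed $m$ there is a notion of compatibility with two properties.*

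1. *On $\mathcal E$, the configurations incompatible with any given list of fewer than $m$ configurations have weight $\lesssim t$.*
2. *The weight $S$ of the lists of $m$ configurations, each compatible with its predecessors, satisfies $\mathbb E(S1_{\mathcal E})\lesssim t^m$.*

*Then $X\lesssim t$ on $\mathcal E$, except with probability $N^{-5}$.*

*Proof.* On $\mathcal E$, if $X>N^at$ with $a>0$ fixed, then $S\ge(N^at/2)^m$. Apply Markov's inequality with $m>6/a$, and let $a$ tend to zero slowly. ∎

To estimate weights we use *walkers*, which choose an edge at each vertex with probability proportional to $W$. Over $O(\log N)$ edges, weights and walker probabilities agree up to a constant factor.

### A.3 The first update

Call the points of $V_1$ *marks*. A step $y\to y'$ is *admissible* if $|y'-\Phi(y)|\le\frac12+\Delta_1\phi(y)$. Marks have two admissible steps and other points almost surely have one. Steps from integer lifts at distance $d\ge1$ arrive at distance at least $\lambda d-1-2\Delta_1>d-1$. So distances between lifts never decrease.

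Let $t_*=\lceil\log N/\log\lambda\rceil+1$. Let $U$ be a union of at most $\kappa^3$ arcs of length at most $NM_0^{-1/2}$, let $v$ be a point, and let $w\ge1$. An admissible path $y_0,\dots,y_t$ with $1\le t\le t_*$ is *trapped* if $y_0,\dots,y_{t-1}\in U$, and either $t=t_*$ or $y_t$ is within $w$ of one of $v,y_0,\dots,y_{t-1}$.

**Lemma 3.** *Let $\Gamma=\kappa^{C\log N/\log M_0}$, with $C=C(\lambda,\mu)$ large.*

*(a) At most $\Gamma w$ grid points start a trapped path.*

*(b) Suppose $|M_sx/N-j|\le1$, and condition on all variables except $\zeta=\zeta^s_j$. Then $x$ starts a trapped path with probability at most $\Gamma w/(a_sN)$.*

*Proof.* Lift the path to $\mathbb R$. If a point lies in a specified lifted arc of $U$, each of the next $b=\lfloor\log M_0/(4\log\mu)\rfloor$ points lies in a specified interval of length $N$. This interval can be chosen independently of $\zeta$. Specifying the arc every $b$ steps therefore locates every $y_l$ within $N$, with at most $(3\kappa^3)^{t_*/b+1}$ possibilities.

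Fix one possibility and the value of $t$. Backward contraction gives $y_l=\Phi^{-(t-l)}(y_t)+O(1)$. If $y_t$ is near $v$, let $y^*$ be the relevant lift of $v$. If $y_t$ is near $y_l$, let $y^*$ be the relevant root of $y-\Phi^{-(t-l)}(y)=kN$. There are $O(t_*)$ choices of $y^*$, and $y_t=y^*+O(w)$. If $t=t_*$, take any fixed $y^*$ within $N$ of $y_t$. In every case
$$y_0=\Phi^{-t}(y^*)+O(w),\qquad \Phi(y_0)-\Phi^{-(t-1)}(y^*)=O(w).$$
The first relation proves (a). For (b), both $y^*$ and $\Phi^{-1}$ are nonincreasing in $\zeta$, while $\Phi(x)$ increases at rate at least $a_sN$. ∎

By taking $\nu$ small we make $\Gamma$ as small a power of $N$ as we need.

An *exploration* follows admissible paths one after another, with at most $\kappa^2$ steps in all. It *visits* a point when it takes a step from it, and this reveals the variables $\zeta^s_j$ that affect the point. Its choices at marks depend only on revealed variables and independent randomness.

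A visit is *$s$-fresh* if it is more than $4N/M_s$ from all previous visits. At such a visit the nearest $\zeta^s_j$ is unrevealed. So, conditionally on the other variables, $\Phi$ is uniform on an interval of length at least $a_sN$. A *run* consists of the steps from one fresh visit until the next fresh visit or the end of the path. It is *$w$-special* if it has at least $t_*$ steps, or arrives within $w$ of an earlier visit or of a target $v$ known when it starts.

**Lemma 4.** *For $s=0,1$, the probability of at least $k$ runs that are $w$-special is at most $(\Lambda_sw/N)^k$.*

*Proof.* The visits of a run stay within $4\kappa^2N/M_s$ of the points visited up to its start. By Lemma 3(b), summed over targets, each run is special with conditional probability $O(\kappa^2\Gamma w/(a_sN))$. There are at most $\kappa^2$ runs. ∎

Put $\rho=NM_1^{-2/3}$. A point of a path is a *return* if it is within $\rho$ of an earlier point. An admissible path is *short* if it has at most $\kappa^2/2$ steps and visits at most $3j_*$ marks.

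**Lemma 5.** *Let $\epsilon_0$ be small, independently of $\nu$, and let $k$ be a large constant. Let $Z$ be the set of $x$ for which one of the following fails for the short paths from $x$. It is likely that $|Z|\le M$.*

- *(Z1) The points of the path are distinct, and its returns lie in $k$ time intervals of length $t_*$.*
- *(Z2) No admissible path stays at a distance in $[1,\rho]$ from it, at equal times, for $2\log^2N$ steps.*
- *(Z3) Any $\log^5N$ consecutive visits include at most $k$ marks. Any $\kappa\log^5N$ consecutive visits include a mark.*
- *(Z4) At least half of any $j_*$ consecutively visited marks are central.*
- *(Z5) If two short paths from $x$ with the same end are explored in turn, the second has no $1$-fresh visit.*

*Proof.* First consider any admissible path with $\tau$ steps. A visit that is not $1$-fresh is within $C\mu^\tau N/M_0$ of $\mathcal P$, so it is not a mark. A fresh visit is a mark with conditional probability $O(1/\kappa)$. By a union bound it is likely that all such paths visit $O(1)$ marks. Work on this event.

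Fix $x$, the lengths of the paths, and their words of choices at marks. There are at most $CM_0^6\kappa^4$ possibilities for each $x$. It suffices to bound each failure probability by $O(\Lambda_1/N)$, since $|Z|$ then has expectation at most $M^{1/2}$ on this event.

Lemma 4 gives (Z1), using $s=0$ first with $w=1$ and then with $w=\rho$. It gives (Z5) using $s=1$ and $w=1$. Under (Z1), all but $kt_*$ visits are $1$-fresh, and the other visits include only $O(1)$ marks.

For (Z2), put $a=\min(\lambda-1,1)$. If $\Phi(y)$ lies between $a/3$ and $2a/3$ below a half-integer, the distance from $y$ to any point on its right strictly increases. The symmetric condition handles points on the left. Except with probability $e^{-c\log^2N}$, each condition occurs at least $4/(\lambda-1)$ times in every $\log^2N$ steps. From that distance onwards the separation grows geometrically.

The first part of (Z3) follows from the bound $O(1/\kappa)$ at fresh visits. For the second, add to $U$ the $\frac12NM_0^{-1/2}$-neighbourhood of $\mathcal P$. Apply Lemma 3(b) at the last fresh visit no later than the start of a stay in this neighbourhood. Except with probability $\Lambda_1/N$, no stay lasts $t_*$ steps. So in any $\kappa\log^5N$ steps there are $c\kappa\log^4N$ fresh visits whose image under $f$ is at least $\frac13NM_0^{-1/2}$ from $\mathcal P$. Each leads to a point with $\phi=1$ with conditional probability at least $1/3$. Each fresh visit to such a point is a mark with probability at least $1/\kappa$. The chance of no mark is at most $e^{-c\log^4N}$.

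For (Z4), a fresh mark is noncentral with conditional probability at most $2\epsilon_0$. Choose $\epsilon_0$ so that $2^{j_*}(3\epsilon_0)^{j_*/3}\le N^{-4}$. ∎

**Lemma 6.** *Explore $\pi$ and then $\pi'$.*

*(a) Suppose they reach the same end from different points, and $\pi'$ has no $1$-fresh visit. Then this end is a return of $\pi$.*

*(b) Suppose they satisfy (Z1) and (Z2) and visit no common point. Then any $\log^5N$ consecutive visits of $\pi'$ include a $1$-fresh one.*

*Proof.* (a) The two points preceding the end are more than $N/(2\mu)$ apart, because distances between lifts do not decrease. The one on $\pi'$ is within $4\kappa^2N/M_1$ of a visit of $\pi$, which therefore is not the last visit. Its successor on $\pi$ is within $\rho$ of the end.

(b) Call a point *crowded* if it is within $\rho$ of another point of its own path. By (Z1), each path has $O(\log N)$ crowded points, and $O(\log N)$ points in any arc of length $\rho$. Take a stretch of $\pi'$ without fresh visits. Remove its returns and its visits within $4N/M_1$ of crowded points of $\pi$. This removes $O(\log^2N)$ times.

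At each remaining time $\pi'$ is within $4N/M_1$ of an uncrowded point of $\pi$. At consecutive remaining times these points must be consecutive on $\pi$. By (Z2), each remaining piece has length $O(\log^2N)$. ∎

**Proof of Proposition 1.** By (Z3), an edge of $G_1$ leaving a vertex outside $Z$ has at most $\kappa\log^5N$ steps. So any bounded number of walkers form an exploration.

*(Q1).* Centrality is (Z4). Repeats within one path are returns, and they number $O(1)$ by (Z1) and (Z3). Disjoint paths of $G_1$ give disjoint grid paths $\pi,\pi'$. Apply Lemma 4 with $s=1$ and $w=N/M$, and take a union bound over starting points and words. It is likely that only $O(1)$ runs of $\pi'$ arrive in cells visited by $\pi$. By Lemma 6(b) and (Z3), each run contains $O(1)$ marks, as does the stretch before the first run.

*A weak preliminary bound.* Fix a simple $j_*$-edge path $\pi$ from $z$ to $v$. Any other such path is obtained from $\pi$ by detours. By (Z1) at its fork, each detour rejoins $\pi$ further ahead. By (Z5) and Lemma 6, it rejoins at a return of $\pi$ and has $O(\log^5N)$ steps, hence $O(1)$ marks.

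The returns lie on $O(1)$ edges of $\pi$, and each edge receives at most one detour. So there are only $(\log N)^{O(1)}$ such paths. Centrality now gives $B_{j_*}(z,v)\le N^{-c_1}$, with $c_1>0$ independent of $\nu$. Take $\nu$ so small that $\Gamma\le N^{c_1/2}$.

*(Q2) and (Q3).* Use Lemma 2. Call a path compatible if, when explored after its predecessors, it has a $0$-fresh visit within its first $n_1$ edges. By Lemma 3(a), all but $O(1)$ of the first $n_1$ vertices of an incompatible path lie in a set of $\Gamma$ points determined by the predecessors. These paths have weight $O((\Gamma N^{-c_1})^{n_1/j_*-2})$. This is at most $N^{-2}$ when $n_1/\log N$ is large.

A compatible path that ends at $v$, or closes a loop, contains a special run with $s=0$ and $w=1$. By Lemmas 4 and 2, both families have weight $\lesssim\Lambda/N$. Summing over $v\in A$ gives (Q2), and summing over $v\in Z$ completes (Q3).

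*(Q4) and (Q5).* By Lemma 4, a walker from a fixed point has a return with probability at most $\Lambda\rho/N$. This bounds the contribution of paths that come back to their own cell.

Consider a lens or junction. The probability that its second arm has a $1$-fresh visit and later meets the first arm is $\lesssim\Lambda_1/N$. Otherwise the first arm has a return, by Lemma 6(a). In that case Lemma 3(a) leaves at most $\kappa^2\Gamma$ possible starts for the second arm. Consequently
$$\mathbb E\Big[\sum_uD(u)+\sum_{u\ne u',\,I(u)=I(u')}J(u,u')\Big]\lesssim N\big(\Lambda_1/M+\kappa^2\Gamma\Lambda M_1^{-2/3}\big).$$
It is therefore likely that both sums are at most $NM_1^{-3/5}$. Multiplying by $B_t(z,u)\lesssim\Lambda/N$, once or twice, gives (Q4) and (Q5). ∎

### A.4 Subsequent updates

Condition on $\mathcal F_i$, with $G_i$ regular and $i<\ell$. Write $n,\delta,q,d$ for the quantities at level $i$. Edges of $G_i$ will be called *steps*.

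A vertex *passes* if it belongs to $V_{i+1}$. This has probability at most $C/\kappa$, and at least $c/\kappa$ for a central vertex. A step is *open* if its source passes or if $F$ uses it. Openness depends only on the variable $\xi_{i,I}$ of the source's cell, and has probability
$$\omega(e)\le p(e)+C/\kappa\le W(e).$$
Simple paths of $G_{i+1}$ expand to simple open paths of $G_i$, and disjoint paths have disjoint expansions.

Exploring a vertex now reveals the variable of its cell. A vertex is *stale* if its cell was explored earlier. A *window* is a set of steps whose sources are unexplored and form at most two disjoint simple paths, with at most $10n$ vertices in all. Suppose a window has $O(\log\log N)$ stale sources. Distinct cells are independent and $W\ge1/\log N$, so
$$\mathbb P(\text{the window is open}\mid\text{past})\lesssim W(\text{window}).\tag{1}$$
If we also require a specified vertex to pass, and its cell was unexplored before the window, we gain a factor $1/\kappa$.

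**Lemma 7.** *Suppose $Kq\le N^{-c}$. The following is likely. For every simple open path $\gamma$ with at most $K$ steps and $O(\log N)$ passes, and every simple path $\pi$ with at most $10n$ vertices that is disjoint from $\gamma$, at most $\log\log N$ vertices of $\gamma$ lie in cells of $\pi$.*

*Proof.* Fix the start of $\gamma$ and its choices at passes. Explore it until the assertion first fails for some $\pi$. Until then, by (Q1), inequality (1) applies to every window that continues $\gamma$.

Fix a possible witness $\pi$. By (Q1), any $n$ consecutive vertices of $\gamma$ include $O(1)$ in cells of $\pi$. So failure requires $c\log\log N$ such visits more than $n$ steps apart. By (1) and (Q2), each has conditional probability $\lesssim q$ at a specified time. Summing over the times gives $(KqN^{o(1)})^{c\log\log N}$. There are only polynomially many starts, words and witnesses. ∎

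The same proof applies to a path followed by $F$, with any number of passes, if we reveal all remaining variables of each visited cell.

Put $K=\kappa\log^7N$. By Lemma 7 we may use (1) whenever the explored set is a bounded union of the paths it describes. We say that an event *costs* $a$ if its conditional probability, summed over its possible times, is $\lesssim a$. Costs of successively explored disjoint windows multiply.

**Lemma 8.** *The following statements are likely. Parts (a)–(c) concern simple open paths.*

*(a) Any $10n$ consecutive vertices include $O(1)$ passes, and any $\kappa\log^5N$ include at least one.*

*(b) Two disjoint paths with $O(\log N)$ passes, explored in turn, contain $O(1)$ stale passes.*

*(c) Any $2\kappa$ consecutive vertices include $o(\log N)$ passes. At least half of any $j_*$ consecutive passes are central in $G_{i+1}$.*

*(d) Two simple paths of $G_{i+1}$ with $O(\log N)$ edges have $O(1)$ maximal common subpaths.*

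*Proof.* In each part we fix starting vertices and words, and finish with a union bound over polynomially many choices.

(a) A fixed simple path with $10n$ vertices has $O(1)$ vertices in each cell. It contains $k$ passes with probability at most $(Cn/\kappa)^{ck}$. For the second claim, (Q1) and Lemma 7 show that a third of the vertices encountered are central and not stale. Each of these passes with conditional probability at least $c/\kappa$.

(b) Consider a stale pass at least $3n$ steps along its path. If its cell was first explored within the preceding $n$ steps of that path, then (Q4) and the extra factor in (1) give cost $K\eta/\kappa$. Otherwise the last $n$ steps end in one of $O(K)$ known cells, at cost $K^2q$. Both costs are $\lesssim\eta$. By (a), from $k$ stale passes we can select $ck-O(1)$ with disjoint windows.

(c) By (b) we may ignore stale passes. The probability of $k$ other passes in $2\kappa$ steps is at most $C^k/k!$. Take $k=\lceil\log N/\sqrt{\log\log N}\rceil$.

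The triangular density is Lipschitz. So at a vertex that is not stale, the probability of a noncentral pass is at most $2\epsilon_0$ times the probability of a pass, plus $C\kappa^{-2}$. Each successive such pass is therefore noncentral with conditional probability at most $3\epsilon_0$. The choice of $\epsilon_0$ in Lemma 5 suffices.

(d) Suppose $\pi'$ makes many detours from $\pi$. Expand both paths in $G_i$, and end each detour where it first meets $\pi$. The detours have disjoint interiors and distinct forks, and they land on distinct $G_{i+1}$-edges of $\pi$. By (a), we can select many detours of one of the following kinds, whose forks are well separated and whose landing points are well separated. We discard the $O(1)$ detours that fork or land near the start of $\pi$.

1. *The detour has more than $n$ steps.* Explore it after $\pi$. Its last $n$ steps cost $K^2\delta$.
2. *It has at most $n$ steps and lands more than $n$ steps ahead.* Explore it once its fork has been reached and any window in progress is complete. The $n$ steps of $\pi$ leading to the landing point cost $K^2\delta$.
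3. *It has at most $n$ steps and lands behind its fork.* Together with the preceding steps of $\pi$, it closes a loop. By (Q2) and (Q3), this costs $K(K\delta+d)$.
4. *It has at most $n$ steps and lands at most $n$ steps ahead.* It forms a lens whose fork passes. This costs $K^2q$ if the fork's cell was explored before the window, and $K\eta/\kappa$ otherwise, by (Q4).

Every cost is $\lesssim\eta$, so a large constant number of detours beats the union bound. ∎

**Proof of Proposition 2.** Parts (b) and (c) of Lemma 8 give (Q1) for $G_{i+1}$. Choose $n'=n_{i+1}\ge4n$, of order $\log N$, so that every simple $n'$-edge path has weight at most $N^{-3}$. We prove the other properties in order, using Lemma 2 and a union bound over $z,z',A$.

*(Q2) and (Q3).* By Lemma 8(a), there is a constant $k_1$ such that $k_1$ consecutive vertices of a simple $G_{i+1}$-path span at least $10n$ steps. Call a path compatible if, within its first $n'$ edges, it has $k_1$ consecutive vertices that lie on none of its predecessors.

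By Lemma 8(d), the first $n'$ edges of an incompatible path consist of $O_m(1)$ subpaths of predecessors, separated by gaps of bounded length. There are $(\log N)^{O_m(1)}$ possibilities. Their total weight is at most $N^{-2}$.

Now explore compatible walkers in turn. Each has a stretch of at least $3n$ steps through unexplored vertices. After that stretch it either meets a predecessor, at cost $K^2\delta\lesssim\delta_{i+1}$, or realizes the required event through unexplored vertices. Ending in $A$ then costs $K(\delta+\Lambda\kappa^i|A|/N)$. Reaching $\dagger$ or closing a loop costs $K(K\delta+d)\lesssim d_{i+1}$. Lemma 2 gives (Q2) and (Q3).

*(Q4).* A configuration consists of an initial path of $2n'$ edges, followed by a path or lens counted by $D$. Call it compatible if the initial path followed by either arm is simple, and the part after time $n'$ avoids all predecessors. By (Q2) and (Q3) at level $i+1$, the other configurations have weight $\lesssim d_{i+1}\le\eta$.

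For a compatible configuration, a return to the same cell is a stale pass, and costs $\eta$ as in Lemma 8(b). A lens expands to a lens of $G_i$, ending where its arms first meet. If one arm has more than $n$ steps, explore it last, at cost $K^2\delta$. Otherwise case 4 above gives cost $\eta$.

*(Q5).* Let $\pi,\pi'$ be the two paths, each consisting of $4n'$ initial edges and an arm. Their *main parts* begin at time $3n'$. Call the pair compatible if both paths are simple and, apart from the common end of $\pi$ and $\pi'$, each main part avoids the other path. We also require both main parts to avoid all predecessors.

We bound the weight of the other pairs using (Q2)–(Q4) at level $i+1$.

- If one path is not simple, the other either is not simple or reaches a specified end. The weight is $\lesssim d_{i+1}^2$.
- Suppose the main part of $\pi$ meets a predecessor or one of the first $2n'$ vertices of $\pi'$. Sum over those vertices of $\pi'$, then over $\pi$, then over the rest of $\pi'$. The weight is $\lesssim\delta_{i+1}^2$. The symmetric case is the same.
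- In the remaining case the paths share a vertex before their end, at times at least $2n'$ on both. The last such vertex on $\pi$ starts a lens. Applying (Q4) to one path and (Q2) to the other gives weight $\lesssim\delta_{i+1}\eta$.

For a compatible pair, first explore both paths up to their main parts. Let $y$ be the first common vertex of the expanded arms, which start at $u$ and $u'$.

If both $u$ and $u'$ are within $n$ steps of $y$, explore both paths until $4n$ steps before these vertices. The remainder up to $y$ is one window, so (Q5) gives cost $K^2\delta\eta$.

Otherwise suppose that $u$ is more than $n$ steps before $y$, and explore $\pi'$ first. Then $\pi$ must enter the cell of $u'$, and reach $y$ in a later, disjoint window. This costs $K^4q\delta$. Both costs are $\lesssim\delta_{i+1}\eta$, and Lemma 2 applies. ∎

### A.5 Proof of Proposition 3

The bound is trivial for $i=1$. Keep the notation of A.4, and assume $|R_i|\le L=L_i$. We show that, on the likely events above, $|R_{i+1}|$ has expectation $\lesssim L/\kappa^2$. Markov's inequality then gives the result. The argument is an analogue of Kolmogorov's survival estimate for critical branching processes.

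**Removing light vertices.** Put
$$\beta(u)=\sum_{z\in R_i}B_{4n}(z,u),\qquad H=\{u\in R_i:\beta(u)\ge\kappa^{-4}\}.$$
By Lemma 8(c), every $v\in R_{i+1}$ passes and ends a simple open path with $2\kappa$ steps. Each of the last $\kappa+1$ vertices of this path lies in $R_i$ and ends a simple open $4n$-step path from $R_i$.

By (1), the expected number of such vertices outside $H$ is $\lesssim L\kappa^{-4}$. By Lemma 8(c), each of them leads to only $N^{o(1)}$ possible ends $v$. It remains to count the passing vertices that end an open $\kappa$-step path within $H$.

**Comparison with a branching process.** Unfold the paths of $H$ that end at $v$ into a tree of depth $\kappa$. Let $v$ pass, and let each edge of the tree be open, independently and with the true marginal probabilities. The probability $\chi_t(v)$ of an open path from depth $t$ satisfies
$$\chi_0=1_H,\qquad \chi_{t+1}(v)=1-\prod_{e:u\to v,\ u\in H}\{1-\omega(e)\chi_t(u)\}\quad(v\in H).$$

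Explore backwards from $v$, testing the incoming edges of each vertex reached. The real and independent explorations can be coupled until two tested nodes, counting the root, lie in the same cell.

At the first such coincidence, the two nodes $u,u'$ and their paths up to their first common node form one of four configurations:

- a simple path returning to its own cell;
- a cycle;
- a lens;
- a junction with $I(u)=I(u')$.

All edges except the first edge of each arm are open. Summing over the remaining path to $v$ contributes $O(\kappa)$, because the values of $\omega$ out of a vertex sum to at most $1+C/\kappa$.

Use $1_H\le\kappa^4\beta$, and apply (Q3)–(Q5), or (Q2) to the last $n$ steps of a longer arm. The sum over $v$ of the probabilities that the coupling fails is
$$\lesssim\kappa^C(L\eta+L^2\delta\eta)\le L\kappa^{C+4}\Lambda\eta\le L/\kappa^2 ,$$
where $C$ is an absolute constant. Since $v$ passes with probability $O(1/\kappa)$, it now suffices to prove $S_\kappa\lesssim L/\kappa$, where $S_t=\sum_v\chi_t(v)$.

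**Decay of the survival probabilities.** If $\chi=1-\prod_e(1-a_e)$ with $a_e\in[0,1]$, then
$$\chi^2+2\chi\le\sum_e(a_e^2+2a_e).$$
For two factors this follows from $\chi=a_1+a_2-a_1a_2\le a_1+a_2$, and induction gives the general case.

Put $E_t=\sum_v(\chi_t(v)^2+2\chi_t(v))$. This sequence is nonincreasing and lies between $2S_t$ and $3S_t$. At a central vertex, $\sum_e\omega(e)^2\le1-c$. So, with $j=j_*$,
$$E_{t+j}\le(1+Cj/\kappa)E_t-c\sum_{s<j}\ \sum_{u\text{ central}}\chi_{t+s}(u)^2.\tag{2}$$

Next iterate $\chi_{t+1}(v)\le\sum_e\omega(e)\chi_t(u)$ backwards for $j$ steps, stopping at the first central source. By (Q1), a path that is never stopped is not simple. Such paths from $H$ have total weight $\lesssim\kappa^4Ld$. Hence
$$S_{t+j}\le2\sum_{s<j}\ \sum_{u\text{ central}}\chi_{t+s}(u)+L/\kappa^3.\tag{3}$$

Suppose that $E_\kappa\ge L\log^4N/\kappa$. By (2), (3) and the Cauchy–Schwarz inequality, for $t+j\le\kappa$,
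$$E_t-E_{t+j}\ge\frac{cE_{t+j}^2}{jL}-\frac{CjE_t}\kappa .$$
Divide $[0,\kappa]$ into blocks of length $j$. The sequence can halve in only $O(\log N)$ blocks. In every other block, $1/E_t$ increases by at least $c/(jL)$. Thus $E_\kappa\le Cj^2L/\kappa$, a contradiction. ∎

### A.6 Proof of Theorem 2

Work on the likely events of Propositions 1–3 and of Lemma 8 at every level.

**Upper bound.** Consider an orbit segment with distinct points that avoids $Z$. By (Z3) and Lemma 8(a), it visits $V_\ell$ every $\kappa^\ell N^{o(1)}$ steps. These visits form a simple path of $G_\ell$, and all but $n_\ell$ of them lie in $R_\ell$. The segment therefore has length $\lesssim\kappa^\ell L_\ell\le M_1\sqrt N$.

Before repeating, an orbit visits $Z$ at most $M$ times. Hence, for every $x$,
$$T(x)+P(x)\le M^2\sqrt N\le N^{1/2+\varepsilon}.$$

**The start of a typical orbit.** Let $x$ be uniform on the grid and independent of $h$. By Lemma 4, it is likely that its first $\kappa^2/2$ iterates are distinct.

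For $t\le\kappa^2/2$, the expected number of pairs $y,y'$ with $F^t(y)=F^t(y')$ is at most $N(\Lambda+\Gamma)$. To see this, explore the orbit of $y$ first. If the second orbit has a $0$-fresh visit, use Lemma 4, and otherwise use Lemma 3(a). By the Cauchy–Schwarz inequality, the probability that $F^t(x)\in Z$ and $|Z|\le M$ is $O((M\Lambda/N)^{1/2})$. It is therefore likely that the first $2n_1+1$ visits to $V_1$ form a simple path of $G_1$.

**Continuation through the levels.** The first visit to $V_i$ is determined by $x$ and $\mathcal F_i$. Apply (1) to the path followed by $F$. The probability that its first $2n_i$ edges form a simple path, but its first $K=\kappa\log^7N$ edges do not, is $\lesssim K(K\delta_i+d_i)$. A simple $K$-step path contains more than $2n_{i+1}$ passes. By induction, at every level it is likely that the first $2n_i$ edges form a simple path.

Let $i$ be the largest index with $\delta_i\le M_1^{-2}$. Then $q_i,d_i\le2\delta_i$. By the argument for the upper bound, the simple part of the orbit in $G_i$ has at most $K_*=\kappa^{\ell-i}L_\ell N^{o(1)}$ edges, and
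$$K_*\delta_i\lesssim\Lambda\kappa^{3-(\ell-i)}\le\Lambda\kappa^4M_1^{-1/2}.$$
So Lemma 7, and hence (1), applies along this entire part.

By (Q2) and (Q3), the probability that it ends at $\dagger$, at one of its last $2n_i$ vertices, or at one of its first $n_i+1$ vertices is $\lesssim K_*\delta_i$. Otherwise both the cycle and the transient contain a simple $n_i$-edge path of $G_i$.

By Lemma 8(c), a simple $n_{l+1}$-edge path of $G_{l+1}$ contains at least $2\kappa$ edges of $G_l$. So the cycle and the transient each have length at least $\kappa^{i-1}N^{-o(1)}\ge\sqrt N/M$. This holds with probability at least $1-N^{-c}$ over $(h,x)$. Markov's inequality, applied to the fraction of exceptional $x$, completes the proof. ∎
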